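\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}[section]

\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\MST}{\mathrm{MST}}
\newcommand{\len}{\mathrm{length}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{An approximation scheme for covering by paths, and a $1.582$-approximation
for capacitated vehicle routing, in every fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Capacitated vehicle routing asks for a shortest family of tours from a depot that
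serves $n$ customers, at most $k$ per tour. For Euclidean space of any fixed
dimension and arbitrary $k$, we give a polynomial time algorithm with ratio
$e/(e-1)+\epsilon$; the classical ratio is $2+\epsilon$. The main step is a polynomial
time approximation scheme, in every fixed dimension, for covering the customers by an
arbitrary number of paths from the depot to given destinations. It rests on a structure
theorem: the cost of covering a point set by paths is a nearly convex function of the
flow that the paths must carry.
\end{abstract}

\section{Introduction}
Vehicle routing goes back to the truck dispatching problem of Dantzig and Ramser
\cite{dr}. With a single tour it is the traveling salesman problem (TSP), for which
Arora \cite{arora} gave a polynomial time approximation scheme (PTAS) in every fixed
dimension. Much less is known when the number of routes grows with the input,
particularly outside the plane.

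\smallskip\noindent
{\bf The problems.}
In the \emph{capacitated vehicle routing problem} (CVRP) we have a set $X$ of $n$
customers in $\R^d$, a depot $o$ at the origin, and a capacity $k$. We want tours through
$o$ of least total length such that every customer is served and no tour serves more than
$k$ of them. The quantity $\Rad=\frac2k\sum_{v\in X}|v|$ is a lower bound on the optimum
$\opt$ \cite{hr}.

In the \emph{path cover problem} there is no capacity. Instead we are given destinations
$t_1,\dots,t_m$, not necessarily distinct. We want $m$ paths of least total length, the
$i$-th from $o$ to $t_i$, which together visit $X$. The case $t_1=\dots=t_m$ is the
\emph{$m$-paths problem} of Sitters \cite{sitters}.

Throughout, $d\ge2$ is fixed, and constants in $O(\cdot)$ depend only on $d$.

\smallskip\noindent
{\bf Previous work.}
The tour partitioning of Haimovich and Rinnooy Kan \cite{hr}, applied to Arora's tour,
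gives ratio $2+\epsilon$ for CVRP in $\R^d$. Blauth, Traub and Vygen \cite{btv} improved
slightly on tour partitioning in general metrics, and Friggstad, Grandoni and Mousavi
\cite{fgm} brought the Euclidean ratio slightly below $2$. Approximation schemes for very
small or very large $k$ appear in \cite{hr,aktt,acl,kd}.

For arbitrary $k$, Das and Mathieu \cite{dm} gave a quasi-polynomial time scheme in the
plane, and Jayaprakash and Salavatipour \cite{js} gave one in doubling metrics. Sitters
\cite{sitters} reached time $n^{O_\epsilon(\log\log n)}$ in the plane, and singled out
the $m$-paths problem as the core difficulty in every dimension. Recently Friggstad,
Grandoni, Mousavi, Ren and Salavatipour \cite{fgmrs} announced a PTAS for Euclidean CVRP.
We understand it to concern the plane, although we have not seen its full text. We know
of no PTAS for either problem that works in all fixed dimensions.

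\smallskip\noindent
{\bf Our results.}
\begin{theorem}[Main Theorem]\label{thm:paths}
For every fixed $d$, the path cover problem in $\R^d$, and in particular the $m$-paths
problem, has a deterministic $(1+\epsilon)$-approximation algorithm running in time
$C(\epsilon)\,(n+m)^{O(1)}$.
\end{theorem}

\begin{theorem}\label{thm:cvrp}
For every fixed $d$ and $\epsilon>0$, a deterministic polynomial time algorithm finds a
solution of CVRP in $\R^d$, for arbitrary $k$, of length at most
\[
(1+\epsilon)\opt+\frac{\Rad}{e-1}\;\le\;\Big(\frac e{e-1}+\epsilon\Big)\opt .
\]
\end{theorem}

Theorem~\ref{thm:cvrp} falls short of a PTAS for CVRP in every dimension, and we leave
that question open. Our method treats all routes as interchangeable, whereas vehicles with
different loads are not. The term $\Rad/(e-1)$ is what we pay for this.

\smallskip\noindent
{\bf Where previous approaches fail.}
Arora's patching removes crossings of a facet by cancelling them in pairs. It cannot
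remove many paths that all have to get across. The schemes of \cite{dm,js} therefore
record how many routes use each portal. In dimension $d$ a facet has about $\log^{d-1}n$
portals, so for $d\ge3$ even one bit per portal is too much for polynomial time.

\smallskip\noindent
{\bf Overview of our approach.}
We do not enumerate the large interfaces at all. We dissect space only until each cube is
sparse enough for a dynamic program, and let a linear program decide how the cubes are
joined. The linear program returns a convex combination of solutions for each cube. Our
Structure Theorem says that a single solution is almost as good as the combination.

To prove it we interleave two solutions, using the first in some regions and the second
in the others. At a suitable scale their difference is a bundle of nearly parallel
strands. We label each strand by the average of the unit vectors pointing to it from the
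other strands. These labels cancel in pairs, so they disturb flow conservation very
little. Their mean square is about $1/3$ or more, however the strands are arranged. They
can therefore drive a random walk that ends with a choice of one solution almost
everywhere.

To get tours from paths we run a relay. A vehicle that reaches its destination with room
to spare takes over a piece of another path.

Section~\ref{sec:alg} gives the algorithms and derives both theorems from three
statements: Lemma~\ref{lem:dp} (proved in Section~\ref{sec:dp}),
Theorem~\ref{thm:structure} (Section~\ref{sec:structure}) and Theorem~\ref{thm:relay}
(Section~\ref{sec:relay}). Section~\ref{sec:derand} removes the randomness.

\smallskip\noindent
{\bf Related work.}
Shifted dissections and patching come from Arora \cite{arora}, and the split by distance
to the depot from Adamaszek, Czumaj and Lingas \cite{acl}. Measuring sparsity by local
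spanning trees is due to Bartal, Gottlieb and Krauthgamer \cite{bgk}. Paths from the depot
that collect customers on the way were used for CVRP in \cite{btv}. Interleaving two
solutions along their difference is a discrete form of lamination from the calculus of
variations; see \cite{fm}. The labels are the spatial ranks of multivariate statistics
\cite{chaudhuri}, and we bound them by a symmetrization over triples in the spirit of
Melnikov \cite{melnikov}.

\section{The Algorithm}\label{sec:alg}
Both algorithms are run separately on each band of Lemma~\ref{lem:bands}. We prove the
theorems with $O(\epsilon)$ in place of $\epsilon$, for small $\epsilon$. Logarithms are
binary. We ignore the routine rounding of lengths to rationals.

\begin{algorithm}[ht]\caption{Approximation scheme for path cover}\label{alg:paths}
\begin{algorithmic}[1]
\STATE Perturb the instance and dissect it into leaves (Section~\ref{sec:pre}). If the
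root is a leaf, solve the instance directly (Section~\ref{sec:proofs}).
\STATE Solve the linear program \eqref{eq:lp}. Let $\bar b_Q$ be the mean boundary it
assigns to leaf $Q$.
\STATE Round each $\bar b_Q$ to an integer vector $b_Q$. Cover the customers of $Q$ with
boundary $b_Q$, using Lemma~\ref{lem:dp}.
\STATE Add a shortest flow that corrects the total boundary, and a doubled tree joining
all nets to $o$. Decompose the result into $m$ paths.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]\caption{Approximation algorithm for CVRP}\label{alg:cvrp}
\begin{algorithmic}[1]
\STATE If the band is easy (Section~\ref{sec:tours}), use Lemma~\ref{lem:easy}.
\STATE Otherwise place destinations in proportion to the customers and apply
Theorem~\ref{thm:paths}.
\STATE Turn the paths into tours by the relay of Section~\ref{sec:relay}.
\end{algorithmic}
\end{algorithm}

\subsection{Preprocessing}\label{sec:pre}
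The two lemmas of this subsection are proved in Appendix~\ref{sec:tools}.

\smallskip\noindent
{\bf Bands.} Input points located at $o$ cost nothing. Choose $\theta\in[0,1)$ uniformly,
and put every other input point $v$ in band $\lfloor\epsilon\ln|v|+\theta\rfloor$. In the
path cover problem, a band without destinations is given one destination at $o$. The
resulting closed walk can be prefixed to any path.

\begin{lemma}\label{lem:bands}
For either problem, the expected sum of the optima of the bands is at most
$(1+2\epsilon)\opt$.
\end{lemma}

From now on there is one band. Its smallest distance to $o$ is at least
$\rho=e^{-1/\epsilon}$ times its largest.

\smallskip\noindent
{\bf Perturbation.} Consider a path cover instance. Let $\Delta=2^L$ be the least power
of two such that $\Delta\ge(n+m)/\epsilon$ and $L$ exceeds a large constant depending on
$\epsilon$ and $d$. In particular $1/\log L\le\epsilon$ and $1/L\le\epsilon\rho$. Scale so
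that the farthest point is at distance $\Delta/4$ from $o$, and round all coordinates to
integers. This changes costs by $O(n+m)=O(\epsilon)\opt$. We have
$\opt=\Omega(\rho m\Delta)$, and we include $o$ in $X$.

Let $K$ be a power of two in $[L^2,2L^2]$, and put
\[
W=2^{\lceil\log^{24}L\rceil},\qquad q=2KLW .
\]
Thus $W$ exceeds every fixed power of $L$, while $\log q=(\log L)^{O(1)}$.

\smallskip\noindent
{\bf Randomized dissection.} Enclose the instance in a \emph{root} cube of side $2\Delta$
with half-integer corners, shifted by a uniform vector of $\{0,\dots,\Delta-1\}^d$. Write
$\ell(Q)$ for the side of a cube $Q$. Starting from the root, split $Q$ into $2^d$ equal
cubes whenever $\MST(X\cap Q)>W\ell(Q)$. The unsplit cubes are the \emph{leaves}. A unit
cube is never split.

\begin{lemma}\label{lem:pack}
If the root is split, the sides of all cubes created sum to $O(L\cdot\opt/W)$.
\end{lemma}

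\noindent
{\bf Nets.} The \emph{net} $Z_Q$ consists of the centers of the $K^d$ equal subcubes of
$Q$.

\subsection{The Structure Theorem}
\begin{definition}[Flows]
A \emph{flow} $f$ is a finite family of directed segments with real weights. It is
\emph{integral} if the weights are positive integers. Its length is the sum of the segment
lengths times the absolute weights. Its \emph{boundary} $\partial f$ assigns to each point
the weight entering it minus the weight leaving it. For a finitely supported vector $b$
with sum zero, $\|b\|$ is the least length of a flow with boundary $b$.
\end{definition}

This is the transportation norm. It is attained by segments between points of the support
of $b$, and by an integral flow if $b$ is integral. By duality,
$\|b\|=\max\sum_z b(z)\phi(z)$ over all $1$-Lipschitz $\phi:\R^d\to\R$. We write $|b|_1$
for $\sum_z|b(z)|$.

\begin{definition}[Covers]
Given point sets $X$ and $Z$, a \emph{cover} is a family of walks, each with both ends in
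$Z$, which together visit $X$. Let $c(b)$ be the least length of a cover with boundary
$b$. Let $\cB$ be the set of integer vectors on $Z$ with sum zero and entries in $[-q,q]$.
For a leaf $Q$ we write $c_Q$ and $\cB_Q$ when the two sets are $X\cap Q$ and $Z_Q$.
\end{definition}

Suppose an integral flow has its boundary on $Z$ and connects every point of $X$ to $Z$.
By Euler's theorem it contains a cover with the same boundary. Also
\begin{equation}\label{eq:lip}
c(b)\le c(b')+\|b-b'\|,\qquad\text{and}\qquad c_Q(0)=O(W\ell(Q))\ \text{ for a leaf }Q .
\end{equation}
A \emph{rounding} of a real vector $\bar b$ on $Z_Q$ with sum zero is an integer vector
$b$ with sum zero, obtained by rounding each entry up or down. One always exists, and
$\|b-\bar b\|=O(K^d\ell(Q))$.

\begin{theorem}[Structure Theorem]\label{thm:structure}
Let $Q$ be a leaf, let $\bar b=\sum_\beta\lambda_\beta\beta$ be a convex combination of
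vectors of $\cB_Q$, and let $b$ be a rounding of $\bar b$. Then
\[
c_Q(b)\le\Big(1+O\Big(\frac1{\log L}\Big)\Big)\sum_\beta\lambda_\beta\,c_Q(\beta)
+O\Big(\frac{W\ell(Q)}{L^2}\Big).
\]
\end{theorem}

\subsection{The linear program}
\begin{lemma}[Dynamic Program]\label{lem:dp}
Let $X,Z\subseteq\{0,\dots,\Delta^2-1\}^d$ with $1\le|Z|\le q$. There is a function
$\tilde c$ on $\cB$ with $c\le\tilde c\le(1+O(1/\log L))\,c$ for which the following tasks
take time polynomial in $\Delta$ and the input size:
\begin{enumerate}
\item given $b\in\cB$, find a cover with boundary $b$ and length at most $\tilde c(b)$;
\item given $y\in\mathbb Q^Z$, minimize $\tilde c(b)-y\cdot b$ over $b\in\cB$.
\end{enumerate}
\end{lemma}

After translating and scaling by $2K$, the lemma applies to each leaf and gives a function
$\tilde c_Q$. Let $b^*$ be the boundary of any $m$ paths from $o$ to $t_1,\dots,t_m$. The
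linear program chooses a probability vector $(\lambda_{Q,\beta})_{\beta\in\cB_Q}$ for each
leaf $Q$, so as to minimize
\begin{equation}\label{eq:lp}
\sum_{Q,\beta}\lambda_{Q,\beta}\,\tilde c_Q(\beta)
+\Big\|b^*-\sum_{Q,\beta}\lambda_{Q,\beta}\,\beta\Big\| .
\end{equation}
The norm is expressed by flow variables between the net points, the depot and the
destinations. There are polynomially many constraints, and the second task of
Lemma~\ref{lem:dp} separates the dual. So the ellipsoid method solves the program in
polynomial time \cite{gls}.

\begin{lemma}\label{lem:lp}
In expectation over the shift, the value of \eqref{eq:lp} is at most
$(1+O(\epsilon))\opt$.
\end{lemma}
\begin{proof}
Cut the optimal paths at the boundaries of the leaves. Extend each piece inside $Q$ at both
ends to the nearest point of $Z_Q$. This gives a cover $f_Q$ of $X\cap Q$. For each of the
$O(L)$ possible sides $\ell$, the paths cross the grid of side $\ell$ an expected
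$O(\opt/\ell)$ times. Hence the extensions have expected total length
$O(L\cdot\opt/K+m\Delta/K)=O(\epsilon)\opt$. Their length also bounds
$\|b^*-\sum_Q\partial f_Q\|$.

If $\len(f_Q)\le LW\ell(Q)$, put all the weight of $Q$ on $\partial f_Q$. This vector is
in $\cB_Q$, since a walk between distinct net points has length at least $\ell(Q)/K$.
Otherwise put all the weight on $0$. By \eqref{eq:lip} this costs $O(\len(f_Q)/L)$, and it
raises the norm in \eqref{eq:lp} by at most $\len(f_Q)$.
\end{proof}

\subsection{From paths to tours}\label{sec:tours}
Consider a band of a CVRP instance, scaled so that $\rho\le|v|\le1$ for all customers. Put
\[
N=n/k,\qquad \eta=\epsilon\rho,\qquad p=\lceil1/\epsilon\rceil .
\]
Since $\Rad\ge2\rho N$, we have $\eta N\le\epsilon\,\Rad$. Let $N_0$ be a large constant
depending on $\epsilon$ and $d$. The band is \emph{easy} if $N\le N_0$ or $k<2p/\eta$.
These two cases are classical \cite{arora,aktt,hr}; Appendix~\ref{sec:tools} gives the
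argument in $\R^d$.

\begin{lemma}\label{lem:easy}
An easy band can be solved within a factor $1+O(\epsilon)$ in polynomial time.
\end{lemma}

If the band is not easy, partition its customers into $J=O(\eta^{-d})$ \emph{cells} of
diameter at most $\eta$. In each cell $C$ choose the location of one customer as the
\emph{hub} $z_C$. If $C$ has $n_C$ customers, place $2\lfloor n_C/k\rfloor$ destinations
at $z_C$. Taking $N_0\ge J$ ensures that there is a destination.

\begin{theorem}\label{thm:relay}
This path cover instance has a solution of length at most $\opt+2\eta N$, where $\opt$ is
the CVRP optimum. Conversely, any solution of length $\Lambda$ can be turned in polynomial
time into a CVRP solution of expected length at most
$\Lambda+\big(\frac1{e-1}+O(\epsilon)\big)\Rad$.
\end{theorem}

\subsection{Proof of Theorems~\ref{thm:paths} and~\ref{thm:cvrp}}\label{sec:proofs}
Suppose first that the root is a leaf, so that $\MST(X)\le2W\Delta$. If $m>LW$, use
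straight segments to the destinations together with a doubled spanning tree. The tree
costs $O(\opt/(\rho L))=O(\epsilon)\opt$. If $m\le LW$, apply Lemma~\ref{lem:dp} to $b^*$,
with $Z$ consisting of the depot and the destinations.

Now suppose that the root is split. By Theorem~\ref{thm:structure} and Lemma~\ref{lem:dp},
the covers of step 3 cost at most $1+O(\epsilon)$ times the first term of \eqref{eq:lp},
plus $O(W/L^2)\sum_Q\ell(Q)$. The correcting flow has length $\|b^*-\sum_Qb_Q\|$. This is
at most the second term of \eqref{eq:lp} plus $O(K^d)\sum_Q\ell(Q)$. The tree of step 4
connects each net, joins it to the net of the parent cube, and joins the root's net to
$o$. It too has length $O(K^d)\sum_Q\ell(Q)$. By Lemma~\ref{lem:pack} all these additional
terms are $O(\opt/L)$. By Lemma~\ref{lem:lp} the expected total is $(1+O(\epsilon))\opt$.

In every case we have an integral flow with boundary $b^*$ that connects all customers to
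$o$. Add an auxiliary arc from each $t_i$ to $o$, take an Euler tour of the component of
$o$, and delete the auxiliary arcs. This gives the $m$ paths.

Theorem~\ref{thm:cvrp} follows from Lemma~\ref{lem:easy} and Theorems~\ref{thm:paths}
and~\ref{thm:relay}, because $\Rad$ is additive over the bands and $\Rad\le\opt$. Both
algorithms are made deterministic in Section~\ref{sec:derand}.\qed

\section{The Dynamic Program}\label{sec:dp}
This section proves Lemma~\ref{lem:dp}. Let $s_0$ be a power of two in
$[\log L,2\log L]$, and put
\[
A=(qL)^{2d},\qquad \kappa=\lceil\log(\log A\cdot\log L)\rceil .
\]
Take a new dissection with half-integer corners and root side $2\Delta^2$, shifted by a
uniform vector of $\{0,\dots,\Delta^2-1\}^d$. Split every cube down to \emph{base cubes}
of side $s_0$. Ties in crossings are broken by a fixed generic infinitesimal translation.
A \emph{wall} is a common facet of two sibling cubes. Each facet of a cube lies in a
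unique wall or on the boundary of the root.

\smallskip\noindent
{\bf The graph.} Subdivide each wall dyadically into \emph{faces}, down to side $1$. For
each of the two sides of the wall, build a tree with a node at the center of every face,
joined to the node of the parent face. The two nodes of a face are joined by a
\emph{bridge} of length zero. In each base cube, take the complete graph on the integer
points inside it and the inner nodes of the unit faces on its boundary. Give all edges
their Euclidean lengths, and call the resulting graph $\Gamma$.

A \emph{center} of a wall $F$ is a unit face $z\subseteq F$. It \emph{opens} the following
bridges:
\begin{itemize}
\item the bridge of $F$ itself;
\item for each $0\le j\le\lceil\log L\rceil$, the bridges of all faces $\kappa$ levels
below the depth-$j$ face containing $z$ (depths are capped at the unit faces).
\end{itemize}
So it opens at most $r=O(2^{\kappa d}\log L)=(\log L)^{O(1)}$ bridges.

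An integral flow in $\Gamma$ is \emph{admissible} if it satisfies three conditions. Its
boundary is in $\cB$ and it connects every point of $X$ to $Z$. It uses each edge at most
$q^2+2$ times. On each wall it uses only bridges opened by a single center. Define
$\tilde c(b)$ as the least length of an admissible flow with boundary $b$, over all
shifts. Clearly $\tilde c\ge c$.

\smallskip\noindent
{\bf The DP table.} For a cube $Q$, let $\Gamma_Q$ consist of the base cubes in $Q$, the
trees and bridges of the walls inside $Q$, and the inner subtrees rooted at the facets of
$Q$. The only edges leaving $\Gamma_Q$ are bridges on its facets and at most one tree edge
per facet. A \emph{configuration} of $Q$ lists:
\begin{enumerate}
\item the centers of the at most $2d$ walls containing the facets of $Q$;
\item how often each of the $O(r)$ usable leaving edges is used in each direction;
\item the partition of the used leaving edges by components of the flow in $\Gamma_Q$,
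noting which components contain a point of $X$ and which contain a point of $Z$.
\end{enumerate}
There are $\Delta^{O(1)}(qr)^{O(r)}=\Delta^{O(1)}$ configurations. The table stores the
cheapest partial flow for each, subject to the rule that a component containing a point of
$X$ contains a point of $Z$ or meets a used leaving edge.

\smallskip\noindent
{\bf Computing the table entries.} A base cube has $(\log L)^{O(1)}$ nodes, so we can
enumerate all its flows. Here we impose conservation off $Z$. At the points of $Z$ we
either impose $b$, or impose the bound $q$ and charge the prices $y$. For a larger cube,
enumerate the configurations of its children and keep the consistent combinations. We run
the program for all $\Delta^{O(1)}$ shifts. This performs both tasks of the lemma exactly.

\smallskip\noindent
{\bf Analysis of the dynamic program.} It remains to bound $\tilde c(b)$. Let $f$ be an
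optimal cover for $b$, with vertices in $X\cup Z$. Move each crossing of a wall to the
center of its unit face. We get a flow in $\Gamma$, at expected cost $O(\len(f)/s_0)$. To
\emph{lift} a crossing to a face $F'$ containing it is to route it up one tree to $F'$,
over the bridge, and down the other tree. This costs $O(\ell(F'))$.

For a face $F$, let $n_F$ be the number of crossings of $f$ in $F$. If a wall has $n_F>A$,
lift all its crossings to $F$. If $n_F\le A$, the faces holding more than $n_F/2$
crossings form a chain, and we choose the center inside the smallest of them. For a
crossing $x$, let $j(x,F)$ be the depth of the last face of this chain that contains $x$.
Lift $x$ to depth $\min\{j(x,F),\lceil\log L\rceil\}+\kappa$. Now only open bridges are
used.

Next we reduce multiplicities. Decompose the flow into at most $|b|_1\le q^2$ simple paths
and a circulation. View the circulation as an undirected multigraph with even degrees.
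Delete pairs of parallel edges until each used edge has one or two copies, and orient what
is left along Euler tours. The boundary and the set of used edges are unchanged, and no
multiplicity has grown. The flow is now admissible.

To bound the cost, fix an axis-parallel hyperplane $H$ at a half-integer position, and
let $n_H$ be the number of times $f$ crosses it. Then $\sum_Hn_H\le\sqrt d\,\len(f)$.
Condition on the coordinates of the shift parallel to $H$. This fixes the dyadic faces of
$H$, and each face $F$ is a wall with probability at most $1/\ell(F)$.

If $n_F>A$, the tree edges used on $F$ have total length
\[
O\Big(\ell(F)\sum_j2^{-j}\min\{n_F,2^{jd}\}\Big)=O\big(\ell(F)\,n_F^{1-1/d}\big),
\]
and each is used $O(q^2)$ times. Over the $O(L)$ levels, the expected cost of these faces
is $O(q^2A^{-1/d}L\,n_H)=O(n_H/L)$.

The faces with $n_F\le A$ charge a crossing $x$ an expected
\[
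O(2^{-\kappa})\sum_{F\ni x}\big(2^{-j(x,F)}+1/L\big).
\]
Group these nested faces by $\lfloor\log n_F\rfloor$. If $F$ is $i$ levels above the
smallest face of its group, then $j(x,F)\ge i$. So each group contributes at most $2$ to
$\sum_F2^{-j(x,F)}$, and the charge is $O(2^{-\kappa}\log A)=O(1/\log L)$. Summing over
$x$ and $H$ proves the lemma.\qed

\section{Proof of the Structure Theorem}\label{sec:structure}
Fix the leaf $Q$, and write $\ell=\ell(Q)$ and $c=c_Q$. Put
\[
\tau=\frac1{\log^2L},\quad \delta=\tau^2,\quad T=\lceil\tau^{-5}\rceil,\quad
I=\lceil T/\delta^3\rceil,\quad W_i=L^{(5d+2)(I+2-i)}\quad(0\le i\le I+1).
\]
Then $I=O(\log^{22}L)$. As $L$ is large, $W_0\le W/L^3$ and $\delta\ge1/L$. The heart of
the proof is the case of a midpoint.

\begin{lemma}\label{lem:mid}
If $b_0,b_1\in\cB_Q$ and $b$ is a rounding of $(b_0+b_1)/2$, then
\[
c(b)\le(1+O(\tau))\,\frac{c(b_0)+c(b_1)}2+O(W_0\ell).
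\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
By Carath\'eodory's theorem for the points $(\beta,c(\beta))$, we may assume that at most
$K^d+2$ weights are nonzero. By \eqref{eq:lip}, both $\|\beta\|$ and $c(\beta)$ are at
most $L^{O(1)}W\ell$ on $\cB_Q$. So for some $a=O(\log L)$ we can round the weights to
multiples of $2^{-a}$, changing the mean vector and the mean cost by $O(W\ell/L^2)$.

We now have $2^a$ vectors of equal weight. Pair them up, replace each pair by a rounding of
its midpoint, and repeat $a$ times in all. By Lemma~\ref{lem:mid}, a round multiplies the
mean cost by at most $1+O(\tau)$ and adds $O(W_0\ell)$. It moves the mean vector by
$O(K^d\ell)$. Since $a\tau=O(1/\log L)$, the theorem follows by applying \eqref{eq:lip} to
$b$ and the last remaining vector.
\end{proof}

\subsection{A sequence of partitions}
We prepare the proof of Lemma~\ref{lem:mid}. Let $f_0,f_1$ be optimal covers for
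$b_0,b_1$. Let $\mu(S)$ be the total length of $f_0$ and $f_1$ inside a set $S$, and let
$|\mu|=\mu(\R^d)$. If $|\mu|\le4W_0\ell$, the lemma follows from \eqref{eq:lip}, because
$\|b_0-b_1\|\le|\mu|$. So assume $|\mu|>4W_0\ell$.

Let $D=f_1-f_0$, viewed as $f_1$ together with the reverse of $f_0$. For a cube $R$, let
$D_R$ be the part of $D$ inside $R$. Let $v(R)\in\R^d$ be the sum of its segments as
vectors. This vector depends only on $\partial D_R$, and
$|v(R)|\le\|\partial D_R\|\le\mu(R)$.

We use a dissection with root side $4\ell$, a random real shift, and depth $O(L)$. A
deepest cube is \emph{exceptional} if it meets two or more segments. After bending the
segments slightly, at total cost at most $1$, we may assume that the exceptional cubes have
total mass at most $1$; see Appendix~\ref{sec:tools}. Note that $1\le\ell\le|\mu|/L$.

Let $\nu(R)$ be the number of times $f_0$ and $f_1$ cross the surface of $R$, plus
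$\sum_{z\in R}|\partial D(z)|$. Thus $|\partial D_R|_1\le\nu(R)$. At each level, the
crossings contribute $O(|\mu|)$ to $\sum_R\ell(R)\nu(R)$ in expectation. Also
$|\partial D|_1\le2K|\mu|/\ell$, since net points are at least $\ell/K$ apart. So we can
fix a generic shift for which
\begin{equation}\label{eq:nu}
\sum_{\text{all cubes }R}\ell(R)\,\nu(R)=O(L^2|\mu|).
\end{equation}

Let $\cP_i$ be the partition obtained from the root by splitting $R$ whenever
$\mu(R)>W_i\ell(R)$ and $R$ is not deepest. Then $\cP_{i+1}$ refines $\cP_i$. The root is
always split, and the split cubes of one level have total side at most $|\mu|/W_i$. Hence
\begin{equation}\label{eq:sides}
\text{the cubes of $\cP_i$ and their ancestors have total side }O(L|\mu|/W_i).
\end{equation}

Let $i\le I$ and $R\in\cP_i$; the notation below depends on $i$ as well. The \emph{parts}
of $R$ are the cubes $S\in\cP_{i+1}$ inside it. A part is \emph{regular} if
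\[
\mu(S)\le W_{i+1}\ell(S)\qquad\text{and}\qquad\ell(S)\le\ell(R)/L^5 .
\]
We collect the negligible terms in
\[
\err(R)=\frac{\ell(R)\nu(R)}{L^3}+L^{5d}\,W_{i+1}\ell(R)+\frac{\mu(R)}L
+\mu(\text{exceptional cubes in }R).
\]
A part that fails the first condition is exceptional, and at most $L^{5d}$ parts fail the
second. So the irregular parts have total mass at most $\err(R)$. By \eqref{eq:nu} and
\eqref{eq:sides},
\begin{equation}\label{eq:err}
\sum_{R\in\cP_i}\err(R)=O(|\mu|/L).
\end{equation}
Finally, the \emph{excess} of $R$ is
\[
\ex(R)=\sum_{\text{parts }S}\|\partial D_S\|-|v(R)|\;\ge\;0 .
\]
It is small when $D$, straightened inside each part, runs in nearly one direction.

\begin{lemma}\label{lem:excess}
$\sum_{i=0}^{I-1}\sum_{R\in\cP_i}\ex(R)\le3|\mu|$.
\end{lemma}

\begin{lemma}\label{lem:step}
Let $i<I$, $R\in\cP_i$ and $\cE(R)=\ex(R)/\delta^3+\err(R)$. There is a function
$g_R:R\to[-1,1]$, constant on each part, such that $G(R)=\int_Rg_R^2\,d\mu$ satisfies
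\[
\|\partial(g_RD_R)\|=O\big(\delta\,G(R)+\cE(R)\big)
\qquad\text{and}\qquad
\delta\,\mu(R)=O\big(G(R)+\cE(R)\big).
\]
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:mid}}
Choose the $T$ indices $i<I$ of smallest total excess. By Lemma~\ref{lem:excess}, their
excess sums to at most $3\delta^3|\mu|$. With \eqref{eq:err}, the sum of $\cE(R)$ over the
chosen partitions is $O(|\mu|)$.

We build a random function $x$ with values in $[0,1]$, starting from $x\equiv1/2$. Call a
point \emph{active} while $\tau\le x\le1-\tau$ there. Go through the chosen indices in
increasing order. At index $i$ the function $x$ is constant on each $R\in\cP_i$. On each
active $R$, add $\pm\tau g_R$ to $x$, with an independent fair sign.

At every point $x$ is a martingale. The step on $R$ raises $\int x^2d\mu$ by
$\tau^2G(R)$ in expectation. Hence $\E\sum G(R)\le|\mu|/\tau^2$, the sum being over all
steps taken. The first bound of Lemma~\ref{lem:step} gives
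\[
\E\,\big\|\partial\big((x-\tfrac12)D\big)\big\|
=\tau\cdot O\big(\delta|\mu|/\tau^2+|\mu|\big)=O(\tau|\mu|).
\]
A point active at the end was active in all $T$ rounds. By the second bound of the lemma,
the expected mass of such points is $O(|\mu|/(T\delta\tau^2))=O(\tau|\mu|)$. Let $\chi$ be
$x$ rounded to the nearer of $0$ and $1$. Then $\E\int|\chi-x|\,d\mu=O(\tau|\mu|)$.

Put $f=\chi f_1+(1-\chi)f_0$. This is an integral flow, and in each cube of $\cP_I$ it
equals $f_0$ or $f_1$. Since $\E x=1/2$ and $f-\frac12(f_0+f_1)=(\chi-\frac12)D$,
\[
\E\Big[\len(f)+\Big\|\partial f-\frac{b_0+b_1}2\Big\|\Big]\le\frac{|\mu|}2+O(\tau|\mu|).
\]
Fix an outcome meeting this bound, and add a shortest integral flow with boundary
$b-\partial f$.

It remains to connect the customers to $Z_Q$. A customer in $S\in\cP_I$ is joined by $f$,
within $S$, to a point of $Z_Q$ or to a crossing on the surface of $S$. Join all these
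crossings to a grid of spacing about $\ell(S)/L^3$ in $S$, and connect that grid. This
costs $O(\ell(S)\nu(S)/L^3+L^{3d}\ell(S))$. Then join the cubes to one another along the
dissection tree, and join the root to $Z_Q$. By \eqref{eq:nu} and \eqref{eq:sides} the
total is $O(|\mu|/L)$. Adding each of these segments in both directions keeps the boundary
equal to $b$ and yields a cover.\qed

\subsection{Proof of Lemma~\ref{lem:excess}}
We first show that for $i\le I$ and $R\in\cP_i$,
\begin{equation}\label{eq:smooth}
\|\partial D_R\|\le\sum_{\text{parts }S}|v(S)|+O(\err(R)).
\end{equation}
Take a $1$-Lipschitz function attaining $\|\partial D_R\|$, and convolve it with a smooth
bump of radius $\ell(R)/L^3$. The result $\phi$ has $|\nabla\phi|\le1$ and second
derivatives $O(L^3/\ell(R))$. Its pairing with $\partial D_R$ is within
$\ell(R)\nu(R)/L^3$ of $\|\partial D_R\|$, and this pairing equals
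$\sum_S\int_{D_S}d\phi$. On a regular part $\nabla\phi$ varies by $O(1/L^2)$, so the
integral is at most $|v(S)|+O(\mu(S)/L^2)$. On an irregular part it is at most $\mu(S)$.
This proves \eqref{eq:smooth}.

Let $a_i=\sum_{R\in\cP_i}|v(R)|$, so that $0\le a_i\le|\mu|$. Applying \eqref{eq:smooth}
to the cubes of $\cP_{i+1}$ gives
\[
\sum_{R\in\cP_i}\ex(R)\le a_{i+2}-a_i+O(|\mu|/L).
\]
The sum over $i<I$ is at most $2|\mu|+O(I|\mu|/L)\le3|\mu|$.\qed

\subsection{Proof of Lemma~\ref{lem:step}}
Write $V=|v(R)|$, $\ex=\ex(R)$ and $\cE'=\delta V+\cE(R)$. In each part $S$, replace $D_S$
by a shortest integral flow $\hat D_S$ with the same boundary. It lies in the closed cube
$S$ and has length at most $\mu(S)$. The flow $\hat D=\sum_S\hat D_S$ has length $V+\ex$.
If $g$ is constant on each part, we write $g\hat D=\sum_Sg(S)\hat D_S$, and then
$\partial(g\hat D)=\partial(gD_R)$.

If $V\le\delta\mu(R)$, take $g_R\equiv1$. Then $G(R)=\mu(R)$ and
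$\|\partial D_R\|\le V+\ex$, so both bounds hold.

Now let $V>\delta\mu(R)$. We will find $g_R$ with
\begin{equation}\label{eq:goal}
\|\partial(g_R\hat D)\|=O(\cE')\qquad\text{and}\qquad G(R)\ge\frac V{3d}-O(\cE').
\end{equation}
As $\delta$ is small, this gives $V=O(G(R)+\cE(R))$, and both bounds of the lemma follow.

\smallskip\noindent
{\bf Strands.} Use orthonormal coordinates $(t,y)\in\R\times\R^{d-1}$ with the $t$-axis
along $v(R)$. Let a dot denote the derivative with respect to arc length $s$. Then
$\int_{\hat D}dt=V$ and $\int_{\hat D}(1-\dot t)\,ds=\ex$. Decompose $\hat D$ into at most
$\nu(R)$ paths and some closed walks. The closed walks have total length at most $\ex$.

Call a point of a path \emph{good} if $1-\dot t$ has average at most $1/4$ on every subarc
containing it. By the Hardy--Littlewood maximal inequality, the other points have total
length $O(\ex)$. Between two good points at arc distance $\sigma$, the coordinate $t$
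grows by at least $3\sigma/4$, and so $y$ moves by less than $t$ does. Hence the good
points of a path, with the gaps between them filled by chords, form the graph of a
$1$-Lipschitz function $y(t)$. The chords have total length $O(\ex)$. Since
$|\dot y|\le\sqrt{2(1-\dot t)}$, the Cauchy--Schwarz inequality bounds the total variation
of all these functions by
\[
\Theta=\sqrt{2\,\ex\,(V+\ex)}\le\delta^2(V+\ex)+\ex/\delta^2=O(\delta\cE').
\]

Let $h=\ell(R)/L^3$. Tile space by randomly shifted \emph{boxes} with side $h$ along $t$
and side $\delta h$ in the other directions. A \emph{strand} is a piece of a graph that
runs from the bottom to the top of a box without leaving it. The graphs lose length
$O(h\nu(R))$ in incomplete slabs at their ends. A piece that spans a slab and has variation
$w$ leaves its box with probability $O(w/(\delta h))$, and has length $O(h)$. So such
pieces lose $O(\Theta/\delta)$ in expectation.

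Call a part \emph{clean} if it is regular and lies in one box. A regular part fails to be
clean with probability $O(1/L)$. We can therefore fix a shift with two properties:
\begin{itemize}
\item the family $\Sigma$ of all strands coincides with $\hat D$, except for portions of
each of total length $O(\cE')$;
\item the parts that are not clean have total mass $O(\cE')$.
\end{itemize}

\noindent
{\bf Ranks.} Let $u(w)=w/|w|$ for $w\ne0$, and $u(0)=0$. In a box with strands
$y_1,\dots,y_M$, define
\[
\rk(t,y)=\frac1M\sum_{j=1}^Mu\big(y-y_j(t)\big)\ \in\R^{d-1},
\]
and put $\rk=0$ if $M=0$. On a clean part, let $\gamma$ be the value of $\rk$ at the center
of the part. On other parts let $\gamma=0$. Both $\rk$ and $\gamma$ have norm at most $1$.

\begin{claim}\label{cl:bdry}
For every $1$-Lipschitz $\phi$, we have $\big|\int_\Sigma\rk\,d\phi\big|=O(\cE')$.
\end{claim}
\begin{claim}\label{cl:osc}
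On the common portion of $\Sigma$ and $\hat D$, we have $\int|\rk-\gamma|\,ds=O(\cE')$.
\end{claim}
\begin{claim}\label{cl:var}
$\int_\Sigma|\rk|^2\,ds\ge V/3-O(\cE')$.
\end{claim}

By Claims~\ref{cl:osc} and~\ref{cl:var},
\[
\int_R|\gamma|^2d\mu\ge\int_{\hat D}|\gamma|^2ds\ge V/3-O(\cE').
\]
Let $g_R$ be the coordinate of $\gamma$ that contributes most to the left side. This gives
the second bound in \eqref{eq:goal}. By Claims~\ref{cl:bdry} and~\ref{cl:osc},
$\int_{\hat D}g_R\,d\phi=O(\cE')$ for all $1$-Lipschitz $\phi$. By duality this is the
first bound. It remains to prove the claims.

\begin{proof}[Proof of Claim~\ref{cl:bdry}]
Fix a box. For $i<j$ put $w_{ij}=y_i-y_j$ and
$\psi_{ij}(t)=\phi(t,y_i(t))-\phi(t,y_j(t))$. Since $u$ is odd, the box contributes
\[
\frac1M\sum_{i<j}\int u(w_{ij})\,d\psi_{ij}.
\]
We have $|\psi_{ij}|\le|w_{ij}|$, and $|u(w_{ij})'|\le|w_{ij}'|/|w_{ij}|$ wherever
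$w_{ij}\neq0$. Integrate by parts on each maximal interval where $w_{ij}\ne0$. The boundary
terms vanish, except at the bottom and top of the box, where they are $O(\delta h)$. In the
remaining integral the factors $|w_{ij}|$ cancel, so
\[
\Big|\int u(w_{ij})\,d\psi_{ij}\Big|\le O(\delta h)+\int\big(|y_i'|+|y_j'|\big)\,dt .
\]
The box thus contributes at most $O(\delta Mh)+\sum_i\int|y_i'|\,dt$. The sum of $Mh$ over
all boxes is at most $V+\ex$. So the total is $O(\delta(V+\ex)+\Theta)=O(\cE')$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:osc}]
Say that a clean part $S$ is \emph{near} a strand of its box if their distance is at most
$\ell(S)/\delta$. Suppose $S$ is not near strand $j$. On $S$ the vector $y-y_j(t)$ has norm
at least $\ell(S)/\delta$ and varies by $O(\ell(S))$. So $u(y-y_j(t))$ varies by
$O(\delta)$. Such terms contribute $O(\delta(V+\ex))$ to the integral.

A strand has length at most $2h$. For each side $\sigma\le h$ it is near
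$O(\delta^{-d}h/\sigma)$ clean parts of side $\sigma$, each of mass at most
$W_{i+1}\sigma$, where $R\in\cP_i$. Summing over the $O(L)$ sides, the parts near one
strand have mass $O(L\delta^{-d}W_{i+1}h)$. Only $O((L^3/\delta)^d)$ boxes meet $R$. As
$\delta\ge1/L$,
\begin{equation}\label{eq:near}
\sum_{\text{boxes}}\frac1M\sum_{j=1}^M\mu(\text{parts near strand }j)
=O\big(L^{5d}W_{i+1}\ell(R)\big)=O(\cE').
\end{equation}
The remaining terms on clean parts contribute at most twice this amount. The parts that are
not clean contribute $O(\cE')$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:var}]
For three points $y,y',y''$ of $\R^{d-1}$, consider
\[
u(y-y')\cdot u(y-y'')+u(y'-y)\cdot u(y'-y'')+u(y''-y)\cdot u(y''-y').
\]
If the points are distinct, this is the sum of the cosines of the angles
$\alpha_1,\alpha_2,\alpha_3$ of a possibly flat triangle. That sum equals
$1+4\prod_a\sin(\alpha_a/2)\ge1$. If exactly two points coincide the expression equals $1$,
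and if all coincide it equals $0$. Expanding the square and symmetrizing over triples, we
get at each $t$
\[
\sum_{i=1}^M|\rk(t,y_i)|^2
=\frac1{M^2}\sum_{i,j,l}u(y_i-y_j)\cdot u(y_i-y_l)
\ge\frac M3-\frac1{3M}\,\#\{(i,j):y_i=y_j\}.
\]
Integrate over $t$ and sum over the boxes. The first term gives
$\frac13\int_\Sigma dt\ge V/3-O(\cE')$. For the second, consider a point of strand $i$ that
also lies on strand $j$, allowing $i=j$. It is outside the common portion with $\hat D$, or
in a part that is not clean, or in a part near strand $j$. By \eqref{eq:near} the second
term therefore gives $O(\cE')$. Finally, $ds\ge dt$.
\end{proof}

\section{Proof of Theorem~\ref{thm:relay}}\label{sec:relay}

\subsection{Tours give paths}
Take an optimal CVRP solution. Assign each tour fractionally to the cells, with weight
$1/k$ for each customer it serves there. A tour has total weight at most $1$, and cell $C$
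receives $n_C/k$. By the integrality of bipartite matching, we can give each cell $C$
exactly $\lfloor n_C/k\rfloor$ tours that visit it, using no tour twice.

Cut each such tour at a customer of its cell, direct both halves away from $o$, and extend
both to the hub. Prefix the unassigned tours to any path. This solves the path cover
instance with length at most $\opt+2\eta N$.

\subsection{Paths give tours}
Assign each customer to one path that visits it. We build \emph{half-tours}: walks from $o$
to a hub that serve at most $k/2$ customers. Two half-tours ending at the same hub form a
tour. At most one per hub is left over, and it returns straight to $o$. These returns cost
at most $J$ in total.

\smallskip\noindent
{\bf Packets and labels.} Let $s=\lfloor k/(2p)\rfloor$. As the band is not easy,
$(1-\eta)k\le2ps\le k$. Put
\[
\alpha=\frac1{(1+1/p)^p-1}=\frac1{e-1}+O(\epsilon),\qquad
\pi_j=\frac\alpha p\Big(1+\frac1p\Big)^{p-j}\quad(1\le j\le p),\qquad\pi_{p+1}=0 .
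\]
Then $\sum_j\pi_j=1$ and
\begin{equation}\label{eq:pi}
\pi_j-\pi_{j+1}=\pi_{j+1}/p\qquad(j<p).
\end{equation}
Consider the Markov chain that moves from $j>1$ to $j-1$, and from $1$ to $j$ with
probability $(\pi_j-\pi_{j+1})/\pi_1$. The distribution $\pi$ is stationary for it.

Divide the customers of each path, in order, into \emph{blocks} of $\lceil k/\eta\rceil$,
the last possibly smaller. A path without customers has one empty block. There are at most
$2N$ first blocks and at most $\eta N$ others.

Treat the blocks independently. Choose $a\in\{1,\dots,s\}$ uniformly, and call the
customers numbered $a,a+s,a+2s,\dots$ in the block \emph{leaders}. Each leader starts a
\emph{packet}. The customers before the first leader form an initial packet, possibly
empty. Label the packets, in order, by the stationary chain. The label is the number of
packets for which the vehicle must still have room.

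\smallskip\noindent
{\bf The relay.} Cut each path at the start of every block but the first. Also cut it at
every leader whose preceding packet has label $1$. Extend both new ends at a cut to the hub
of the cell containing the cut. Call the pieces \emph{legs}. The expected number of cuts is
at most $\eta N+\pi_1n/s=O(N)$, so the extensions cost $O(\eta N)$.

Labels decrease by one along a leg. If the first label is $j$ and the last is $j'$, we say
that the leg \emph{needs} $j$ and \emph{leaves} $j'-1$. The difference is its number of
packets. For a cell $C$ and $1\le j\le p$, let $U_{Cj}$ count the legs that start at a
leader cut in $C$ and need $j$. For $j<p$, let $V_{Cj}$ count the paths with destination
$z_C$ whose last leg leaves $j$.

For each $C$ and $j<p$, match as many legs of the second kind as possible to legs of the
first kind, and concatenate them at $z_C$. Every leg that still has no predecessor and does
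not start at $o$ receives a new segment from $o$ to its starting hub. The need strictly
decreases along a concatenation, so no cycle forms. Each resulting walk starts at $o$, ends
at a hub, and serves at most $p$ packets. It is therefore a half-tour.

\smallskip\noindent
{\bf The cost of the new segments.} Each new segment has length at most $1$. Those at block
starts cost at most $\eta N$.

A customer is a leader with probability $1/s$, so
$\E U_{Cj}=(\pi_j-\pi_{j+1})\,n_C/s$. The legs with $j=p$ therefore cost, in expectation,
\[
\sum_C|z_C|\,\frac{\alpha\,n_C}{ps}
\le\frac\alpha{1-\eta}\cdot\frac2k\sum_{v\in X}(|v|+\eta)=\alpha\,\Rad+O(\eta N).
\]
For $j<p$, equation \eqref{eq:pi} makes supply and demand nearly equal:
\[
\E U_{Cj}=\frac{n_C}{ps}\,\pi_{j+1}\le\frac{2n_C}{(1-\eta)k}\,\pi_{j+1},
\qquad
\E V_{Cj}=2\Big\lfloor\frac{n_C}k\Big\rfloor\pi_{j+1}.
\]
Let $Y_{Cj}$ be $U_{Cj}-V_{Cj}$ minus its mean. The number of unmatched legs counted by the
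$U_{Cj}$ with $j<p$ is at most
\[
O(\eta N+J)+\sum_{C,j}|Y_{Cj}| .
\]
Each $Y_{Cj}$ is a sum of at most $3N$ independent centered terms, one per block, each of
size $O(p/\eta)$. Hence $\sum_{C,j}\E|Y_{Cj}|=O(Jp^2\sqrt N/\eta)$. For large $N_0$, both
this and $J$ are at most $\eta N$.

The expected total length is thus at most $\Lambda+\alpha\,\Rad+O(\eta N)$. Since
$\eta N\le\epsilon\,\Rad$, the theorem follows.\qed

\section{Derandomization}\label{sec:derand}
The offset $\theta$ produces only linearly many partitions into bands, and the dissection
has $\Delta^d$ shifts. We try them all. The random choices of Section~\ref{sec:structure}
occur only in the analysis.

In the relay, bound $|Y_{Cj}|$ by $\sqrt N+Y_{Cj}^2/\sqrt N$. The expected sum of these
bounds is $\sqrt N$ times a constant depending on $\epsilon$, so it is still at most
$\eta N$ for large $N_0$. The bound on the cost is now a quadratic function of the
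indicators of cuts and labels. Fix the offsets first, and then the labels one at a time.
The conditional expectation of the bound can be computed at each step, because the labels
of a block form a Markov chain with $p$ states. So we can always make a choice that does
not increase it.

\appendix
\section{Technical Tools}\label{sec:tools}

\begin{proof}[Proof of Lemma~\ref{lem:bands}]
Let $v,w$ be consecutive points of an optimal route, named so that $0<|v|\le|w|$. If they
fall in different bands, reroute the segment between them through $o$. This adds at most
$2|v|$, and happens with probability at most $\epsilon\ln(|w|/|v|)$. The expected increase
is at most $2\epsilon(|w|-|v|)\le2\epsilon|v-w|$. Afterwards every route breaks at $o$ into
walks that each stay in one band. These give a solution for each band.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pack}]
Let $\mathcal T$ be the union of the optimal paths. It is connected and contains $X$. For a
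cube $Q$, let $\omega(Q)$ be the length of $\mathcal T$ in the concentric cube $3Q$. By
averaging, some concentric cube between $Q$ and $3Q$ has its surface crossed at most
$\omega(Q)/\ell(Q)$ times. The part of $\mathcal T$ inside that cube, together with a path
through these crossings, connects $X\cap Q$. So $\MST(X\cap Q)=O(\omega(Q))$.

A split cube therefore has $\ell(Q)=O(\omega(Q)/W)$. At each of the $O(L)$ levels,
$\sum_Q\omega(Q)\le3^d\,\opt$. The children of split cubes add only a constant factor.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:easy}]
Suppose $N\le N_0$. Two tours with at most $k/2$ customers each can be merged, so some
optimal solution has at most $2N_0+1$ tours. For a constant number of tours one can use
Arora's scheme with a customer counter for each tour, as observed in \cite{aktt}.

Section~\ref{sec:dp} also gives this directly. Perturb as in Section~\ref{sec:pre}, and
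take $Z=\{o\}$ and $b=0$. Lift the crossings of all tours together, and reduce
multiplicities for each tour separately. The cost of the walls with $n_F>A$ grows by a
factor $O(N_0)$, which is harmless for large $L$. The table keeps one configuration and one
customer count per tour, and so has polynomial size.

Suppose instead that $N>N_0$ and $k<2p/\eta$. A doubled spanning tree of the customers and
the depot gives a tour of length $O(n^{1-1/d})=O((Nk)^{1-1/d})$. This is at most $\eta N$
for large $N_0$. Tour partitioning \cite{hr} turns it into a solution of length at most
$\Rad+O(\eta N)$.
\end{proof}

\noindent
{\bf Bending the segments.} In Section~\ref{sec:structure}, the optimal covers $f_0,f_1$
may be taken to consist of $\Delta^{O(1)}$ segments between customers and net points,
counted with multiplicity. Replace these segments, one at a time, by two segments through a
point close to the midpoint. Choose this point off the lines spanned by all current
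segments. Polynomially many lines cannot cover a sufficiently large polynomial grid. So the
points can be taken from a grid of spacing $\Delta^{-O(1)}$, with the total length growing
by at most $1$.

Now all segments span distinct lines through points of that grid. Two such lines are either
parallel at distance at least $\Delta^{-O(1)}$, or make an angle of at least
$\Delta^{-O(1)}$. Hence, for a sufficiently small $\sigma=\Delta^{-O(1)}$, the portions of
segments within distance $\sigma$ of another segment have total length at most $1$. A
dissection of depth $O(L)$ has deepest cubes of diameter below $\sigma$. Its exceptional
cubes then have total mass at most $1$, for every shift.

\end{document}
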